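\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textsc{Proof-} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Exact controllability of multidimensional semilinear wave equations up to the blow-up threshold using Besicovitch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In one space dimension, Zuazua proved in 1993 that the equation $y_{tt}-\Delta y+g(y)=f1_\omega$ is exactly controllable when $g(s)=o(|s|\log^2|s|)$, and that blow-up forbids any larger power of the logarithm. In higher dimension, Carleman estimates reach the power $3/2$, under the multiplier condition on $\omega$. We prove exact controllability in every dimension $d\geq2$ for every continuous $g$ with $g(s)=O(|s|\log^2|s|)$, and more generally up to the sharp integral threshold for blow-up. No smallness, sign, parity or differentiability of $g$ is assumed. The pair $(\omega,T)$ satisfies the geometric control condition. We also assume a non-focusing property of the rays, which holds in generic domains, in analytic strictly convex domains, and whenever $\omega$ is a neighborhood of the boundary. Beyond the threshold, we characterize the controllable data for a class of nonlinearities. The proof uses no observability estimate with a variable potential. High-frequency beams sent from $\omega$ along a Besicovitch configuration make the nonlinearity act as a distributed force away from $\omega$.
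\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded connected open subset of $\R^d$, $d\geq2$, whose boundary is of class $C^\infty$ and has no contact of infinite order with a straight line. Let $\omega$ be a nonempty relatively open subset of $\overline\Omega$ and let $T>0$. Set $Q_T:=\Omega\times(0,T)$, $q_T:=(\omega\cap\Omega)\times(0,T)$ and $\Sigma_T:=\partial\Omega\times(0,T)$. Given a continuous function $g:\R\to\R$, we study the system
\begin{equation}\label{NL}
\left\{
\begin{aligned}
&y_{tt}-\Delta y+g(y)=f1_\omega&&\text{in }Q_T,\\
&y=0&&\text{on }\Sigma_T,\\
&(y(\cdot,0),y_t(\cdot,0))=(u_0,u_1)&&\text{in }\Omega,
\end{aligned}
\right.
\end{equation}
with $(u_0,u_1)\in\boldsymbol V:=H^1_0(\Omega)\times L^2(\Omega)$ and a control $f\in L^2(q_T)$. Solutions are such that $(y,y_t)\in C([0,T];\boldsymbol V)$. All the nonlinearities below satisfy
\begin{equation}\label{poly}
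|g(s)|\leq C(1+|s|)^p\quad\text{for some }p\in(1,1+1/d),
\end{equation}
so that $g(y)\in L^2(Q_T)$. The system is \emph{exactly controllable in time $T$} if, for all $(u_0,u_1)$ and $(z_0,z_1)$ in $\boldsymbol V$, there are $f\in L^2(q_T)$ and a solution $y$ of \eqref{NL} with $(y(\cdot,T),y_t(\cdot,T))=(z_0,z_1)$. Uniqueness for the Cauchy problem is not needed; it holds for instance under \eqref{lip} below. The reference result concerns the one-dimensional case.

\begin{theorem}\label{thZ}{\rm\cite{Z93}}
Let $\Omega=(0,1)$, $\omega=(l_1,l_2)$ and $T>2\max(l_1,1-l_2)$. There is $\beta>0$ such that \eqref{NL} is exactly controllable in time $T$ for every $g\in C^1(\R)$ with $\limsup_{|s|\to\infty}|g(s)|/(|s|\log^2|s|)<\beta$.
\end{theorem}

The exponent $2$ is optimal, because of blow-up \cite{Z93}. Cannarsa, Komornik and Loreti \cite{CKL} refined the growth condition with iterated logarithms. M\"unch and Tr\'elat \cite{MT} gave a constructive proof under additional assumptions on $g'$. These results rest on exchanging the roles of $x$ and $t$, which is possible only when $d=1$.

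The multidimensional case is the subject of the open problem \cite{ZZ} of Zhang and Zuazua. Li and Zhang \cite{LZ} obtained the exponent $1/2$ when $\omega$ is a neighborhood of $\partial\Omega$. Under multiplier conditions, Fu, L\"u and Zhang \cite[Theorem 4.5]{FLZ} obtained every exponent below $3/2$. Claret, Lemoine and M\"unch \cite{CLM} reached $3/2$, with a small coefficient and boundary controls. For nonlinearities with the defocusing sign, much faster growth is allowed in \cite{DLZ,JL}, in a time which depends on the data.

The exponent $3/2$ comes from the method. One freezes $g(y)/y$ as a bounded potential $a(x,t)$ and uses that the cost of control is at most $C\exp(C\|a\|_\infty^{2/3})$. The exponent $2$ would require the power $1/2$ in place of $2/3$. But $2/3$ is optimal for systems in even dimension, by a theorem of Duyckaerts, Zhang and Zuazua \cite{DZZ}. The method also needs unique continuation for rough time-dependent potentials, so it does not give the natural geometric condition even for Lipschitz $g$.

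The purpose of this work is to extend Theorem \ref{thZ} to all dimensions, with the sharp growth condition. Let $\theta:[0,\infty)\to[1,\infty)$ be a nondecreasing $C^1$ function such that
\begin{equation}\label{theta}
\theta(s^2)\leq C\theta(s)\quad(s\geq0),\qquad\int_1^\infty\frac{ds}{s\,\theta(s)}=\infty .
\end{equation}
Our only assumption on the continuous function $g$ is
\begin{equation}\label{growth}
|g(s)|\leq h(|s|),\qquad h(s):=(1+s)\,\theta(s)^2 .
\end{equation}
This covers $g(s)=O(|s|\log^2|s|)$ with any constant, as well as $g(s)=O(|s|\log^2|s|\,(\log\log|s|)^2)$.

To state the geometric assumptions, let $X_s(x,v)$ be the position at time $s\in\R$ of the unit speed generalized ray issued from $x\in\overline\Omega$ in the direction $v\in\Sp$. It is continuous in $(s,x,v)$, and $X_{-s}(x,v)=X_s(x,-v)$; see \cite{MS}.

\begin{defi}
A point $x\in\Omega$ is a \emph{focus} if there are $\tau>0$ and a nonempty open set $W\subset\Sp$ such that the rays $X_s(x,v)$, $v\in W$, avoid $\omega$ for $0\leq s\leq\tau$ and are all at the same point at time $\tau$.
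\end{defi}

We assume:
\begin{itemize}
\item[(G)] every ray meets $\omega$ at some time $s\in(0,T)$;
\item[(F)] the set of foci has Lebesgue measure zero.
\end{itemize}
Condition (G) is the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}. It is essentially necessary already for $g=0$. Condition (F) says that the uncontrolled part of the boundary is not a perfect optical instrument. It holds for every $\omega$ if $\Omega$ is generic, or analytic and strictly convex (Proposition \ref{propF}).

\emph{Under {\rm(G)}, {\rm(F)} and \eqref{growth}, we prove that \eqref{NL} is exactly controllable in time $T$} (Theorem \ref{main}). The integral condition in \eqref{theta} cannot be dropped. When $\omega$ is a neighborhood of the boundary, the result holds in any bounded open set, with no condition of type (F) (Theorem \ref{collar}). For nonlinearities such as $-s\log^k(2+|s|)$ with $k>2$, or $-|s|^{p-1}s$, some data cannot be controlled, and Theorem \ref{beyond} says exactly which ones can.

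The proof starts from a fact about the linear equation which is false for $d=1$. For $r<2$, there are controlled linear waves, at rest at times $0$ and $T$, which oscillate between two prescribed values on a given set far from $\omega$ and are arbitrarily small in $L^r$ elsewhere. Their $L^2$ mass does travel to and from $\omega$, but it does so inside a set of tiny measure, where a subquadratic nonlinearity does not see it. Adding such a wave to $y$ replaces $g(y)$ by an average of two values of $g$. Unless $g$ is a bounded perturbation of a linear function, this creates an arbitrary force of at least one sign. A supersolution which grows towards $\omega$ then shows that one sign is enough.

Several ideas are borrowed. Placing wave packets on tubes which are disjoint in one region and heavily overlapping in another is Fefferman's idea \cite{Fe}. The tubes are given by a binary expansion as in Sawyer \cite{Sa} and Keich \cite{Ke}, and Lemma \ref{blind} is a Venetian blind argument (see \cite{Fa}). Relaxation by oscillations goes back to Young; see Tartar \cite{Ta}. Using the nonlinearity to gain control directions is the principle of Coron's return method \cite{Co} and of the method of Agrachev and Sarychev \cite{AS}. For the heat equation, Le Balc'h \cite{LB} showed that a one-sided problem allows the exponent $2$ instead of $3/2$.

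Section \ref{sec2} constructs the localized oscillations, turns them into forces, and proves the controllability results. Section \ref{sec3} discusses sharpness, condition (F), and what is left open. The appendix contains the facts on the linear wave equation that we use.

We write $\Box=\partial_t^2-\Delta$, $\|\cdot\|_m$ for the norm of $L^m(Q_T)$, and $|E|$ for the Lebesgue measure of $E$. Identities between functions hold almost everywhere.

\section{The relaxation method and its analysis}\label{sec2}

Conditions (G), (F) and \eqref{poly} are in force throughout this section. Since $p<1+1/d$, we can fix exponents
$$
\frac{2d}{d+1}<q<\frac2p,\qquad r:=pq<2 .
$$
Let $\A$ be the set of $y$ such that $(y,y_t)\in C([0,T];\boldsymbol V)$, $\Box y\in L^2(Q_T)$, and the Cauchy data of $y$ at times $0$ and $T$ are $(u_0,u_1)$ and $(z_0,z_1)$. It is not empty, as one sees by gluing two free waves with a cutoff in time. Let $\A_0$ be the same set for zero data, and let
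$$
\NN:=\{U\in\A_0:\ \Box U=0\text{ in }Q_T\setminus q_T\}.
$$
The control problem consists in finding $y\in\A$ with $\Box y+g(y)=0$ in $Q_T\setminus q_T$.

Let $\mathcal H^\sigma$ be the Sobolev scale of the Dirichlet Laplacian, and set
$$
Y:=C([0,T];\mathcal H^{1/2})\cap C^1([0,T];\mathcal H^{-1/2}),\qquad Z:=C([0,T];L^{2p}(\Omega)).
$$
Since $2p<2d/(d-1)$, the embedding $Y\subset Z$ is compact. Proposition \ref{linear} in the appendix gives a linear operator $\Lambda:L^2(Q_T)\to\A_0$ such that
\begin{equation}\label{Lam}
\Box\Lambda e=e\ \text{ in }Q_T\setminus q_T,\qquad \Lambda\text{ extends to a compact operator }L^q(Q_T)\to Y.
\end{equation}

\subsection{Rays which start and end in the control region}

For $x\in\overline\Omega$ let $\ell(x):=\inf\{s\geq0:\ X_s(x,v)\in\omega\text{ for some }v\}$, and set
$$
D:=\{(x,t)\in Q_T:\ \ell(x)<t<T-\ell(x)\}.
$$
The function $\ell$ is upper semicontinuous. Applying (G) to a ray which passes through $x$ at time $T/2$ gives $\ell(x)<T/2$, hence $\max\ell<T/2$. Thus $D$ is open, contains $q_T$, and contains a slab $\Omega\times J$, where $J$ is an open interval centered at $T/2$.

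A ray issued from $x\in\Omega$ is \emph{regular} on $[a,b]\ni0$ if it meets $\partial\Omega$ finitely many times, always transversally. For almost every $(x,v)$, the ray is regular on all bounded intervals \cite[Chapter 6]{CFS}. We number the closed segments of a regular ray by integers $k$, with $k=0$ for the one containing $s=0$. Let $s\mapsto X^k_s(x,v)$ be the affine function which coincides with the ray on its $k$-th segment. It depends smoothly on $(x,v)$ near a regular ray. Set
$$
\sA_k(s):=\partial_xX^k_s|_{v^\perp},\qquad \sB_k(s):=\partial_vX^k_s ,
$$
and denote $\partial_s$ by a dot. The billiard flow preserves the form $v\cdot dx$. Hence these maps send $v^\perp$ to $(\dot X^k)^\perp$, and the block matrix with rows $(\sA_k,\sB_k)$ and $(\dot\sA_k,\dot\sB_k)$ is symplectic. We use two consequences, in which $|\cdot|$ is the Hilbert--Schmidt norm.

First, $\sB_k(s)=0$ implies $\dot\sB_k\neq0$. Wherever $\dot\sB_k\neq0$, the function $s\mapsto|\sB_k(s)|$ has a unique minimizer $\tau_k(x,v)\in\R$. It is smooth in $(x,v)$, and
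\begin{equation}\label{tau}
|\sB_k(s)|\geq|\dot\sB_k|\,|s-\tau_k| .
\end{equation}
Second,
\begin{equation}\label{root}
\text{if }\sB_k\neq0,\text{ then }\sA_k+\lambda\sB_k\text{ is singular for some real }\lambda\text{ with }|\lambda|\leq|\sA_k|/|\sB_k| .
\end{equation}
Indeed, if $\sA_k$ is singular, take $\lambda=0$. Otherwise $\sA_k^{-1}\sB_k$ is symmetric, because $\sA_k\sB_k^{\top}=\sB_k\sA_k^{\top}$. Its operator norm is at least $|\sB_k|/|\sA_k|$, so it has a real eigenvalue $-1/\lambda$ of at least that modulus.

\begin{lemma}\label{rays}
For almost every $z^*=(x^*,t^*)\in D$, there are an open ball $O^*\subset D$ centered at $z^*$, an open cap $W\subset\Sp$, numbers $a<0<b$ and $s_0,C_*>0$, a function $\chi\in C_c^\infty((0,T);[0,1])$ and a finite set $\mathcal J$ of nonzero integers, such that the following holds for all $(x,t)\in\overline{O^*}$ and $v\in\overline W$.
\begin{itemize}
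\item[(i)] The ray $X_s(x,v)$ is regular on $[a,b]$, with a fixed set of segment indices, and has no reflection for $|s|\leq s_0$. Moreover $\chi(t+s)=1$ for $|s|\leq s_0$, $\chi(t+s)=0$ for $s\notin(a,b)$, and $X_s(x,v)\in\omega$ when $t+s\in\operatorname{supp}\chi'$.
\item[(ii)] For $k\in\mathcal J$, the function $\tau_k$ is defined and $\partial_v\tau_k\neq0$.
\item[(iii)] If the ray is on its $k$-th segment at time $s\in[a,b]$, with $k\neq0$, then $|\sA_k(s)|\leq C_*$ and
$$
C_*|\sB_k(s)|\geq1\quad\text{if }k\notin\mathcal J,\qquad C_*|\sB_k(s)|\geq|s-\tau_k|\quad\text{if }k\in\mathcal J .
$$
\end{itemize}
\end{lemma}

\pf We may assume that $x^*$ is not a focus and that almost every ray from $x^*$ is regular. Let $W^+$ be the set of $v$ such that $X_s(x^*,v)\in\omega$ for some $s\in(0,T-t^*)$. Define $W^-$ in the same way with $s\in(-t^*,0)$. These sets are open. They are nonempty because $z^*\in D$, and they cover $\Sp$ by (G). Since $d\geq2$, the sphere is connected, so they intersect.

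We thus find $-t^*<a<0<b<T-t^*$ and a cap $W$ of directions with the following property. The rays from $x^*$ are regular on $[a,b]$, have the same segment indices, and lie in $\omega\cap\Omega$ at times $a$ and $b$.

For $k\neq0$, let $W_k$ be the set of $v\in W$ such that $\sB_k$ vanishes at some time $s\in[a,b]$ of the $k$-th segment, necessarily $s=\tau_k$, and $\partial_v\tau_k=0$. It is closed in $W$. If $W_k\neq W$, we shrink $W$ to a cap which avoids $W_k$. If $W_k=W$, then $\tau_k(x^*,\cdot)$ is a constant $\tau\neq0$ on $W$, and $X_\tau(x^*,\cdot)$ is constant on $W$. As $x^*$ is not a focus, one of these rays meets $\omega\cap\Omega$ at a time strictly between $0$ and $\tau$. We take this time as the new $b$, or as the new $a$ if $\tau<0$, and we shrink $W$ around that ray.

In both cases $W_k$ becomes empty, and it stays empty when $W$ and $[a,b]$ are reduced further. After finitely many steps all the $W_k$ are empty. Pick $v^*\in W$, and let $\mathcal J$ be the set of $k\neq0$ such that $\sB_k$ vanishes on the $k$-th segment of the ray $(x^*,v^*)$, within $[a,b]$. By continuity and \eqref{tau}, properties (i)--(iii) hold near $(z^*,v^*)$, with a cutoff $\chi$ which varies only near $t^*+a$ and $t^*+b$.\qed

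\subsection{Localized oscillations of controlled linear waves}

After reflections, a wave built near $z=(x,t)$ in the direction $v$ may refocus near one of the points
$$
\pi_k(z,v):=\big(X^k_{\tau_k(x,v)}(x,v),\ t+\tau_k(x,v)\big)\in\R^{d+1},\qquad k\in\mathcal J .
$$
We first choose the directions so that all these points fall in a small set.

\begin{lemma}\label{blind}
In the setting of Lemma \ref{rays}, for every $\eps>0$ there is an open set $\OO\subset\R^{d+1}$ with $|\OO|\leq\eps$ and the following property. For almost every $z\in O^*$, some $v\in W$ satisfies $\pi_k(z,v)\in\OO$ for all $k\in\mathcal J$.
\end{lemma}

\pf Identify $W$ with an open subset of $\R^{d-1}$. Call an open set $O\subset O^*\times W$ \emph{full} if its projection has full measure in $O^*$. By induction on $\mathcal J$, it is enough to show that if $O$ is full, then $O\cap\pi_k^{-1}(\OO_k)$ is full for some open set $\OO_k$ of arbitrarily small measure.

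Let $(z_0,v_0)\in O$. There is a linear map $L$ such that $\partial_z\pi_k+\partial_v\pi_k\,L$ is singular at this point. If $\partial_z\pi_k$ is singular, take $L=0$. Otherwise, (ii) gives $w$ with $\partial_v\pi_k\,w\neq0$, and we take $L$ sending $-(\partial_z\pi_k)^{-1}\partial_v\pi_k\,w$ to $w$.

Given $\eta>0$, the graph $v=v_0+L(z-z_0)$ over any small enough closed ball $B$ centered at $z_0$ lies in $O$. Its image by $\pi_k$ lies in an open set of measure at most $\eta|B|$. By Vitali's theorem, countably many disjoint such balls cover almost all of $O^*$. The union $\OO_k$ of the corresponding open sets has measure at most $\eta|O^*|$.\qed

We now come to the Besicovitch construction. Fix $\kappa\in(0,1/4)$. For $n\geq1$, let $c_j=1/\kappa$ for $j\leq n$, let $c_j=-1$ for $j\geq2n$, and let $c_j$ be affine in $j$ in between. For $\xi=\sum_{j\geq1}2^{-j}\xi_j\in[0,1)$, in its standard binary expansion, set
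$$
\psi_n(\xi):=\sum_{j=1}^{3n}c_j2^{-j}\xi_j,\qquad \Xi_n:=\bigcup_{0\leq m<2^{3n}}\big[m2^{-3n},(m+\kappa)2^{-3n}\big].
$$
On $[0,1)^d$, we apply $\psi_n$ to each coordinate.

\begin{lemma}\label{besi}
{\rm(i)} For $\xi,\xi'\in\Xi_n^d$, one has $(\psi_n(\xi)-\psi_n(\xi'))\cdot(\xi-\xi')\geq-(1-\kappa)^{-1}|\xi-\xi'|^2$.

{\rm(ii)} Let $\Theta(\xi,\psi)$ be a $C^2$ map from $[0,1]^d\times[-1/\kappa,1/\kappa]^d$ to $\R^d$. Let $\Xi$ be the set of $\xi\in[0,1)^d$ such that $\partial_\xi\Theta+c\,\partial_\psi\Theta$ is singular at $(\xi,\psi_n(\xi))$ for some $c\in[-1,1/\kappa]$. Then the set $\{\Theta(\xi,\psi_n(\xi)):\xi\in\Xi\}$ has measure at most $C/n$, where $C$ depends only on $d$, $\kappa$ and $\|\Theta\|_{C^2}$.
\end{lemma}

\pf (i) It suffices to treat one coordinate. The numbers $1+c_j$ are nonnegative and nonincreasing. Hence $\eta+\psi_n(\eta)=\sum_j(1+c_j)2^{-j}\eta_j$ is nondecreasing on the grid $\eta=m2^{-3n}$. If $\xi>\xi'$ lie in the intervals of $\Xi_n$ with left endpoints $\eta\geq\eta'$, then
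$$
\psi_n(\xi)-\psi_n(\xi')\geq-(\eta-\eta')\geq-(\xi-\xi')/(1-\kappa).
$$

(ii) Let $\xi\in\Xi$, with the associated $c$. Choose $j\in[n,2n]$ with $|c_j-c|\leq C/n$. Let $I_\xi$ be the dyadic cube of side $2^{-j}$ containing $\xi$. For $\xi'\in I_\xi$,
$$
|\psi_n(\xi')-\psi_n(\xi)-c(\xi'-\xi)|\leq C\sum_{i>j}|c_i-c|2^{-i}+C2^{-3n}\leq C2^{-j}/n .
$$
Since $2^{-j}\leq1/n$, Taylor's formula gives
$$
\Theta(\xi',\psi_n(\xi'))=\Theta(\xi,\psi_n(\xi))+(\partial_\xi\Theta+c\,\partial_\psi\Theta)(\xi'-\xi)+O(2^{-j}/n).
$$
So the image of $I_\xi$ has diameter $O(2^{-j})$ and lies within $O(2^{-j}/n)$ of a hyperplane. Its measure is at most $C|I_\xi|/n$. The maximal cubes among the $I_\xi$ are disjoint and cover $\Xi$, and we sum over them.\qed

\begin{prop}\label{osc}
Let $E\subset D$ be measurable, $\alpha\in(0,1)$ and $\eps>0$. There are a measurable set $E'\subset E$ with $|E'|=\alpha|E|$ and a function $U\in\NN$ such that
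$$
\|U-(1_{E'}-\alpha1_E)\|_r\leq\eps .
$$
\end{prop}

\pf The property, required for all $\eps$, is stable under finite disjoint unions of sets $E$ and under approximation of $E$ in measure. The balls $O^*$ of Lemma \ref{rays} cover almost all of $D$. So we may assume that $E$ is an open subset of one of them. Below, $C$ depends only on $\Omega$, $T$, $r$ and the data of Lemma \ref{rays}. Fix $\kappa\in(0,1/4)$ and put $\gamma:=1/r-1/2>0$. Let $\OO$ be given by Lemma \ref{blind}, with $|\OO|^\gamma\leq\kappa$.

\smallskip
\emph{Step 1: bushes.} Let $z_0=(x_0,t_0)\in E$ and $v_0\in W$ be such that $\pi_k(z_0,v_0)\in\OO$ for all $k\in\mathcal J$. For $0<\mu\leq\kappa^2/\sqrt d$, $\delta>0$ and $n\geq1$, set
$$
x(\xi):=x_0+\mu\delta\xi,\qquad P(\xi):=v_0+\mu\psi_n(\xi),\qquad v(\xi):=P(\xi)/|P(\xi)|,\qquad \xi\in\Xi_n^d .
$$
Then $||P|-1|\leq\kappa$. We take $\mu$ and $\delta$ so small that $2\delta\leq\min(s_0,C_*^{-2})$ and that Lemma \ref{rays} applies to these points and directions, for all $\xi\in[0,1]^d$ and all values of $\psi_n$ in $[-1/\kappa,1/\kappa]^d$.

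The set $x(\Xi_n^d)$ is a finite disjoint union of closed cubes $I$, of total volume $(\kappa\mu\delta)^d$. On each of them the direction is a constant $v_I$. We associate with $I$ the tube
$$
\Gamma_I:=\{(X_s(x,v_I),t_0+s):\ x\in I,\ a\leq s\leq b\}.
$$
These tubes are pairwise disjoint for $0\leq s\leq(1-2\kappa)\delta$. Indeed, suppose that $x+sv=x'+sv'$ with $x\neq x'$ and $s>0$. Lemma \ref{besi}(i) gives
$$
-\frac{|x-x'|^2}{(1-\kappa)\delta}\leq(P-P')\cdot(x-x')=-s\,\frac{|P|+|P'|}2\,|v-v'|^2\leq-\frac{1-\kappa}{s}|x-x'|^2,
$$
so that $s\geq(1-\kappa)^2\delta>(1-2\kappa)\delta$.

We call \emph{bush} the union $\BB$ of the tubes over $0\leq s\leq(1-2\kappa)\delta$. It is compact and contains $z_0$. Whatever $n$ is,
\begin{equation}\label{bush}
\operatorname{diam}\BB\leq4\delta,\qquad|\BB|=(1-2\kappa)\,\delta\sum_I|I|=(1-2\kappa)(\kappa\mu)^d\delta^{d+1}.
\end{equation}

\emph{Step 2: the tubes outside the bush.} For each $I$, split the times $t=t_0+s\in(0,T)$ into four sets:
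\begin{itemize}
\item $\TT^1_I$ corresponds to $0\leq s\leq(1-2\kappa)\delta$;
\item $\TT^2_I$ corresponds to the rest of $-2\kappa\delta\leq s\leq(1+\kappa)\delta$;
\item $\TT^3_I$ consists of the other times with $s\in[a,b]$ at which, for some $x\in I$ and $k\in\mathcal J$, the ray $(x,v_I)$ is on its $k$-th segment and $|s-\tau_k(x,v_I)|\leq2C_*^2\delta$;
\item $\TT^4_I$ consists of all the remaining times.
\end{itemize}
We have $|\TT_I^2|=5\kappa\delta$. Since $\operatorname{diam}I\leq\delta$ and the $\tau_k$ are Lipschitz, $|\TT^3_I|\leq C\delta$.

As $\mu,\delta\to0$, the part of $\Gamma_I$ above $\TT_I^3$ approaches the points $\pi_k(z_0,v_0)$, uniformly in $n$ and $I$. We fix $\mu=\mu(z_0)$ so that this part lies in $\OO$ for all small $\delta$.

To treat $\TT_I^4$, fix $s\in[a,b]$ and $k$, and consider
$$
\Theta(\xi,\psi):=X_s^k\Big(x_0+\mu\delta\xi,\ \frac{v_0+\mu\psi}{|v_0+\mu\psi|}\Big),\qquad
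(\partial_\xi\Theta+c\,\partial_\psi\Theta)|_{v^\perp}=\mu\delta\Big(\sA_k(s)+\frac{c}{|P|\delta}\,\sB_k(s)\Big).
$$
Suppose that $x(\xi)\in I$, that $t_0+s\in\TT_I^4$, and that the ray $(x(\xi),v_I)$ is on its $k$-th segment at time $s$. We claim that this map is singular for some $c\in[-1,1/\kappa]$. If $k=0$, then $\sA_0=\mathrm{Id}$ and $\sB_0=s\,\mathrm{Id}$. We take $c=-|P|\delta/s$, which is admissible because $s\notin[-2\kappa\delta,(1+\kappa)\delta]$. If $k\neq0$, Lemma \ref{rays}(iii) gives $|\sA_k|/|\sB_k|\leq1/(2\delta)$, and \eqref{root} provides $c$ with $|c|\leq1$.

Apply Lemma \ref{besi}(ii), sum over $k$ and integrate in $s$. The union over $I$ of the parts of $\Gamma_I$ above $\TT_I^4$ has measure $O(1/n)$, for fixed $\kappa,\mu,\delta$. We choose $n=n(z_0,\delta)$ so that this union lies in an open set $\OO_\BB$ with
\begin{equation}\label{compress}
|\OO_\BB|^\gamma\leq\kappa|\BB| .
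\end{equation}

\emph{Step 3: superposition.} By \eqref{bush}, almost every $z_0\in E$ belongs to arbitrarily small bushes for which $|\BB|/(\operatorname{diam}\BB)^{d+1}$ is bounded below by a positive constant depending on $z_0$. Vitali's theorem for regular families of closed sets \cite[Chapter IV, \S3]{Saks} applies. It gives finitely many disjoint bushes contained in $E$ which cover $E$ up to a set of measure at most $\kappa$. From now on, $I$ runs over the cubes of all these bushes, and $\delta_I$ is the corresponding $\delta$. By \eqref{bush}, $\sum_I\delta_I|I|\leq2|E|$.

Proposition \ref{beam} gives, for each tube, a sequence in $\NN$ which tends weakly to $0$ in $L^2(Q_T)$. Order the tubes, and choose successively a term $U_I$ far enough in each sequence. Write $U_I^i:=1_{\TT_I^i}U_I$. Then $\sup_t\|U_I(t)\|_{L^2(\Omega)}^2\leq3|I|$, and the following finitely many quantities are as small as we wish:
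\begin{itemize}
\item the $L^2$ scalar products of $U_I^i$ and $U_{I'}^i$ for $I\neq I'$, and the integrals of the $U_I^1$;
\item the $L^2$ norms of $U_I^3$ outside $\OO$, and of $U_I^4$ outside the set $\OO_\BB$ of its bush;
\item the norms $\|U_I^1-V_I\|_2$, where $V_I$ takes the values $1-\alpha$ and $-\alpha$ on the part of $\Gamma_I$ above $\TT_I^1$, and vanishes elsewhere.
\end{itemize}
By almost orthogonality,
$$
\Big\|\sum_IU_I^2\Big\|_2^2\leq C\kappa,\qquad\Big\|\sum_IU_I^3\Big\|_2^2\leq C,\qquad\Big\|\sum_{I\text{ in }\BB}U_I^4\Big\|_2^2\leq C\quad\text{for each bush }\BB.
$$
Let $U:=\sum_IU_I$ and $V:=\sum_IV_I$. H\"older's inequality and \eqref{compress} give
$$
\|U-V\|_r\leq C\sqrt\kappa+C|\OO|^\gamma+C\sum_\BB|\OO_\BB|^\gamma\leq C\sqrt\kappa .
$$
The function $V$ takes the values $1-\alpha$ and $-\alpha$ on the bushes and vanishes elsewhere, and we may assume $|\int V|\leq\kappa$. Changing it on a set of measure $O(\kappa)$, we bring it to the form $1_{E'}-\alpha1_E$ with $|E'|=\alpha|E|$. Since $\kappa$ is arbitrary, the proof is complete.\qed

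\subsection{Oscillations acting as a distributed force}

The next result depends continuously on a parameter, so that it can be used in a fixed point argument.

\begin{prop}\label{relax}
Assume that $g$ has no affine majorant on $\R$. Let $\KK$ be a compact metric space. Let $\zeta\mapsto(y_\zeta,F_\zeta)$ be continuous from $\KK$ to $L^{2p}(Q_T)\times L^2(Q_T)$, with $F_\zeta\geq0$ and $F_\zeta=0$ outside $D$. For every $\eps>0$, there is a continuous map $\zeta\mapsto U_\zeta$ from $\KK$ to a finite-dimensional subspace of $\NN$ such that
$$
\big\|\Lambda\big(g(y_\zeta+U_\zeta)-g(y_\zeta)-F_\zeta\big)\big\|_Y\leq\eps\qquad\text{for all }\zeta\in\KK .
$$
If $g$ has no affine minorant either, the condition $F_\zeta\geq0$ can be dropped.
\end{prop}

\pf Call \emph{admissible} the probability measures $\nu=\alpha\delta_{m(1-\alpha)}+(1-\alpha)\delta_{-m\alpha}$, with $m\geq0$ and $\alpha\in(0,1)$. They are the measures of mean zero carried by at most two points.

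\smallskip
\emph{Step 1: for $s\in\R$ and $F\geq0$, some admissible $\nu$ satisfies $\int g(s+\lambda)\,d\nu(\lambda)=g(s)+F$.} By continuity in $m$, it is enough to show that these averages are not bounded above. If they were bounded by $M\geq g(s)$, we would have
$$
\frac{g(s+b)-M}{b}\leq\frac{M-g(s-a)}{a}\qquad\text{for all }a,b>0 .
$$
For $c$ between the supremum of the left side and the infimum of the right side, $M+c(\cdot-s)$ would be an affine majorant of $g$. If there is no affine minorant, negative values of $F$ are obtained in the same way. The sign of $F$ plays no further role.

\smallskip
\emph{Step 2: finitely many families of measures.} By \eqref{poly} and dominated convergence, for each $R>0$,
\begin{equation}\label{nem}
\Big\|\sup_{|\lambda|\leq R}|g(y'+\lambda)-g(y+\lambda)|\Big\|_q\to0\qquad\text{as }y'\to y\text{ in }L^r(Q_T).
\end{equation}
Let $\eta>0$ and $\zeta\in\KK$. Any bounded set of pairs $(s,F)$ as in Step 1 is covered by finitely many open sets, on each of which a single admissible measure works up to a prescribed error. We use these measures at the points of $D$ where $|y_\zeta|+|F_\zeta|$ is below a large threshold, and $\delta_0$ elsewhere. This gives a measurable family $(\nu_z)_{z\in Q_T}$ of admissible measures, taking finitely many values and equal to $\delta_0$ outside $D$, such that
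$$
\Big\|\int g(y_\zeta+\lambda)\,d\nu_z(\lambda)-g(y_\zeta)-F_\zeta\Big\|_q<\eta .
$$
By \eqref{nem}, the same family works near $\zeta$. Compactness gives families $\nu^1,\dots,\nu^N$, carried by a common interval $[-R,R]$, and a continuous partition of unity $\beta_1,\dots,\beta_N$ on $\KK$, such that
\begin{equation}\label{mix}
\|\overline g_\zeta-g(y_\zeta)-F_\zeta\|_q<\eta,\qquad \overline g_\zeta:=\sum_i\beta_i(\zeta)\int g(y_\zeta+\lambda)\,d\nu^i_z(\lambda).
\end{equation}

\emph{Step 3: realization by waves.} For $n\geq1$, divide $D$ into finitely many measurable cells $E$ of diameter at most $1/n$, on which all the $\nu^i$ are constant. Divide each cell into $n$ parts $E_1,\dots,E_n$ of equal measure. Proposition \ref{osc} gives functions $V_{i,j,E}$, distributed according to $\nu^i$ on $E_j$ and zero elsewhere, and $U_{i,j,E}\in\NN$, such that $\sum\|U_{i,j,E}-V_{i,j,E}\|_r\leq1/n$. Define the continuous weights
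$$
a_{ij}:=n\,\Big|\Big[\frac{j-1}n,\frac jn\Big]\cap\big[\beta_1+\dots+\beta_{i-1},\ \beta_1+\dots+\beta_i\big]\Big|,
$$
and set $U^n_\zeta:=\sum a_{ij}(\zeta)U_{i,j,E}$ and $V^n_\zeta:=\sum a_{ij}(\zeta)V_{i,j,E}$.

We have $\sum_ia_{ij}=1$ and $\sum_ja_{ij}=n\beta_i$. For all but at most $N$ values of $j$, one of the $a_{ij}$ equals $1$. Hence $|V^n_\zeta|\leq R$ and $\|U^n_\zeta-V^n_\zeta\|_r\leq1/n$. On each cell, the distribution of $V_\zeta^n$ differs from $\sum_i\beta_i(\zeta)\nu^i$ by $O(N/n)$ in total variation.

Let $\zeta_n\to\zeta$. We claim that $g(y_{\zeta_n}+U^n_{\zeta_n})$ tends weakly to $\overline g_\zeta$ in $L^q$. Since $y_{\zeta_n}+U^n_{\zeta_n}-V^n_{\zeta_n}\to y_\zeta$ in $L^r$, \eqref{nem} allows us to replace this sequence by $g(y_\zeta+V^n_{\zeta_n})$. By \eqref{nem} again, we may assume that $y_\zeta$ is continuous on $\overline{Q_T}$. The claim then follows by testing against a continuous function, and freezing this function and $y_\zeta$ on each cell.

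Since $\KK$ is compact and $\Lambda:L^q\to Y$ is compact, $\Lambda(g(y_\zeta+U_\zeta^n)-\overline g_\zeta)\to0$ in $Y$, uniformly in $\zeta$. In view of \eqref{mix}, it remains to take $\eta$ small and then $n$ large.\qed

\subsection{Construction of a controlled solution}

We solve the equation forward from $t=0$ and backward from $t=T$, and leave an error in the slab $\Omega\times J\subset D$. For $G\in L^2(Q_T)$, let $v$ be the Dirichlet solution of $\Box v=G$ on $\{t<T/2\}$ with zero data at $t=0$, and on $\{t>T/2\}$ with zero data at $t=T$. Fix a smooth function $\chi_0(t)$ with values in $[0,1]$, equal to $0$ near $T/2$ and to $1$ outside $J$. Set
$$
\mathcal PG:=\chi_0v\in\A_0,\qquad\mathcal RG:=\Box\mathcal PG-G .
$$
The operator $\mathcal P$ is compact from $L^2(Q_T)$ to $Z$. The operator $\mathcal R$ is bounded on $L^2(Q_T)$, and $\mathcal RG=0$ outside $\Omega\times J$. Finally, let $\mathcal C$ be the closure in $Z$ of the unit ball of $Y$. It is a compact convex subset of $Z$.

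\subsubsection{The case of the growth condition \eqref{growth}}

The first condition in \eqref{theta} implies that $\theta$ grows at most like a power of the logarithm, so \eqref{poly} holds for any $p>1$. It also gives $\theta(Ns^N)+\theta(Ns)\leq C_N\theta(s)$ for every $N\geq1$. Put $H(s):=s\,\theta(s)^2$. Distinguishing the cases $s'\leq1+s$ and $s'>1+s$, we find a constant $C_0\geq1$ such that
\begin{equation}\label{split}
h(s+s')\leq C_0h(s)+C_0H(s')\qquad\text{for all }s,s'\geq0 .
\end{equation}
The integral condition in \eqref{theta} is used twice, once in time and once in space.

\begin{lemma}\label{apriori}
Let $\overline y\in\A$. There is $M>0$ such that $\|G\|_2\leq M$ for all $G\in L^2(Q_T)$ and $\rho\in\mathcal C$ satisfying $|G|\leq C_0h(|\overline y+\rho-\mathcal PG|)$.
\end{lemma}

\pf By symmetry we consider only $t<T/2$. With $v$ as above, set
$$
E(t):=2+\int_0^t\|G\|_{L^2(\Omega)},\qquad u(t):=1+\int_0^tE .
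$$
Then $\|(v,v_t)\|_{\boldsymbol V}\leq E$ and $1+\|v\|_{L^2(\Omega)}\leq u$. Let $N:=2p/(p-1)$. Where $|v|\leq E^N$, we have $h(|v|)\leq C\theta(E)^2(1+|v|)$. Elsewhere, $h(|v|)\leq C|v|^{(1+p)/2}\leq CE^{-p}|v|^p$, and the last function is bounded in $L^2(\Omega)$ by Sobolev's inequality. Since $\overline y+\rho$ is bounded in $Z$, \eqref{split} yields
$$
E'=\|G\|_{L^2(\Omega)}\leq C\theta(E)^2u .
$$
Multiply by $E=u'$ and integrate. As $E$ is nondecreasing, we get $E\leq Cu\,\theta(E)$. Since $\theta(E)\leq C\sqrt E$, this gives $E\leq Cu^2$, hence $\theta(E)\leq C\theta(u)$. Therefore $u'\leq Cu\,\theta(u)$. By \eqref{theta}, $u$ is bounded independently of $G$ and $\rho$, and so are $E$ and $E'$.\qed

\begin{lemma}\label{super}
For every compact set $S\subset D$ and every $K>0$, there is a nonnegative function $\Psi\in C^2_c(D)$ such that
$$
\Box\Psi+C_0H(\Psi)+K1_S\leq0\qquad\text{in }Q_T\setminus q_T .
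$$
\end{lemma}

\pf Let $z_0=(x_0,t_0)\in S$ and $m:=\min(t_0,T-t_0)$. There is a ray $X_s$ from $x_0$ which lies in $\omega$ at a time $L_0\in(0,m)$. Along it, $\ell(X_s)+s\leq L_0$ for $0\leq s\leq L_0$. The condition $\ell(x)+s<m$ is open in $(x,s)$, and it is preserved when $s$ decreases. Push the ray slightly into $\Omega$, replace it by an inscribed polygon, erase the loops and round the corners. We obtain a smooth embedded arc $c:[0,L]\to\Omega$, parametrized by arclength, with
$$
c(0)=x_0,\qquad c(L)\in\omega,\qquad\ell(c(s))+s<m .
$$
If $x_0\in\omega$, any short segment will do. Extend the arc slightly at both ends.

For $x$ near the arc, let $\varrho(x)$ be the distance to the arc and $s(x)$ the parameter of the nearest point. Then $s$ and $\varrho^2$ are smooth, $\nabla s\cdot\nabla\varrho^2=0$, and $|\nabla s|=1+O(\varrho)$. Set
$$
\phi(x,t):=(1+\eta)s(x)+2\eta-R\varrho(x)^2-\sqrt{\eta^2+(t-t_0)^2},
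$$
so that $\phi(z_0)=\eta$. Take $\eta$ small and then $R$ large. The set $\{\phi\geq0,\ s\leq L+\eta\}$ is then a compact subset of $D$, and its part $\{s\geq L\}$ lies in $q_T$. On this set, $|\nabla\phi|^2-\phi_t^2\geq\eta$ and $|\Box\phi|\leq C$.

For $\lambda>0$, let $\Phi$ vanish on $(-\infty,0]$ and solve
$$
\Phi'(\sigma)=\lambda\big(\Phi\,\theta(\Phi)+\sigma^2\big)\quad(\sigma>0),\qquad\Phi(0)=0 .
$$
By \eqref{theta}, $\Phi$ is defined on all of $\R$. It is of class $C^2$, and $\Phi''\geq\lambda\theta(\Phi)\Phi'$. For $\lambda\geq2C/\eta$, on the set above,
\begin{equation}\label{piece}
\Box\,\Phi(\phi)\leq-\eta\Phi''+C\Phi'\leq-\frac{\eta\lambda}2\,\theta(\Phi)\Phi'\leq-\frac{\eta\lambda^2}2\big(H(\Phi(\phi))+\phi^2\big).
\end{equation}
Multiply $\Phi(\phi)$ by a nonnegative cutoff equal to $1$ for $s\leq L$ and to $0$ for $s\geq L+\eta$. The result belongs to $C_c^2(D)$, and the cutoff affects \eqref{piece} only in $q_T$.

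Cover $S$ by finitely many sets $\{\phi>\eta/2,\ s<L\}$, which do not depend on $\lambda$. Let $\Psi_1,\dots,\Psi_N$ be the corresponding functions and $\Psi:=\sum\Psi_i$. Since $H(\Psi)\leq C_N\sum H(\Psi_i)$, summing \eqref{piece} gives the result for $\lambda$ large.\qed

\begin{theorem}\label{main}
Let $d\geq2$ and assume {\rm(G)} and {\rm(F)}. Let $g$ be any continuous function satisfying \eqref{growth}, with $\theta$ as in \eqref{theta}. Then \eqref{NL} is exactly controllable in time $T$.
\end{theorem}

\pf Fix $\overline y\in\A$. Subtracting $\Lambda\Box\overline y$, we may assume that $\Box\overline y=0$ outside $q_T$.

\smallskip
\emph{Case 1: $g$ has no affine majorant.} Let $M$ be given by Lemma \ref{apriori}. For a compact set $S\subset\Omega\times J$ and $K>0$, put
$$
b(G):=1_S\max\big(-K,\min(K,\mathcal RG)\big).
$$
Since $q<2$ and $\mathcal R$ is bounded on $L^2$, we can choose $S$ and $K$ so large that
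\begin{equation}\label{trunc}
\|\Lambda(\mathcal RG-b(G))\|_Y\leq\tfrac12\qquad\text{whenever }\|G\|_2\leq M+1 .
\end{equation}
Let $\Psi$ be given by Lemma \ref{super}. For $w\in Z$, define
$$
\mathsf g(w):=
\begin{cases}
0&\text{in }q_T,\\
\max\big(0,\ g(w+\Psi)+\Box\Psi+K1_S\big)&\text{in }D\setminus q_T,\\
g(w)&\text{in }Q_T\setminus D .
\end{cases}
$$
By \eqref{split} and Lemma \ref{super},
\begin{equation}\label{key}
|\mathsf g(w)|\leq C_0h(|w|).
\end{equation}
This bound does not involve $S$, $K$ or $\Psi$, which is why $M$ could be fixed first.

Let $\KK:=\{G:\|G\|_2\leq M+1\}\times\mathcal C$, with the weak topology of $L^2$ on the first factor and the topology of $Z$ on the second. It is convex, compact and metrizable. For $(G,\rho)\in\KK$, define
\begin{gather*}
w:=\overline y+\rho-\mathcal PG,\qquad \widetilde G:=\frac{(M+1)\,\mathsf g(w)}{\max(M+1,\|\mathsf g(w)\|_2)},\\
F:=1_{D\setminus q_T}\big(\mathsf g(w)-g(w+\Psi)-\Box\Psi+b(\widetilde G)\big).
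\end{gather*}
These are continuous functions of $(G,\rho)$ for the norms of $Z$, $L^2$ and $L^2$ respectively. Since $b(\widetilde G)\geq-K1_S$, we have $F\geq0$. Proposition \ref{relax} provides $U\in\NN$, continuous in $(G,\rho)$, such that
$$
e:=g(w+\Psi+U)-g(w+\Psi)-F\in L^2(Q_T)\quad\text{satisfies}\quad\|\Lambda e\|_Y\leq\tfrac12 .
$$
Set $\widetilde\rho:=\Lambda(\mathcal R\widetilde G-b(\widetilde G)-e)$. By \eqref{trunc}, the map $(G,\rho)\mapsto(\widetilde G,\widetilde\rho)$ sends $\KK$ into itself. It is continuous, so it has a fixed point by the Schauder--Tychonoff theorem.

At the fixed point, $|G|\leq|\mathsf g(w)|$. By \eqref{key} and Lemma \ref{apriori}, $\|G\|_2\leq M$, which forces $G=\mathsf g(w)$. Also $\rho\in\A_0$, because it is the image by $\Lambda$ of an $L^2$ function. Hence $y:=w+\Psi+U$ belongs to $\A$. Outside $q_T$,
$$
\Box y=(\mathcal RG-b(G)-e)-(G+\mathcal RG)+\Box\Psi,\qquad g(y)=g(w+\Psi)+F+e,
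$$
and therefore
$$
\Box y+g(y)=F-\big(\mathsf g(w)-g(w+\Psi)-\Box\Psi+b(G)\big).
$$
This vanishes in $D\setminus q_T$ by the definition of $F$. It vanishes outside $D$, where $F=\Psi=\Box\Psi=b(G)=0$ and $\mathsf g(w)=g(w)$. Thus $y$ is a controlled solution.

\smallskip
\emph{Case 2: $g$ has no affine minorant.} Apply Case 1 to $-y$ and to the function $s\mapsto-g(-s)$.

\smallskip
\emph{Case 3: $g$ has an affine majorant and an affine minorant.} They have the same slope $a$, so $g(s)=as+g_0(s)$ with $g_0$ bounded. This case is classical, and we recall the argument. Endow $\A_0$ with the Hilbert norm $\|\Box y\|_2$. The operator $\Box+a:\A_0\to L^2(Q_T\setminus q_T)$ is a compact perturbation of a surjective operator, so its range is closed.

Let $\varphi$ be orthogonal to this range, and extend it by zero to $q_T$. Then $(\Box+a)\varphi=0$ in $Q_T$. By the Holmgren--John theorem \cite{John}, $\varphi(x,t)=0$ wherever $\min(t,T-t)$ exceeds the distance from $x$ to $\omega$ within $\Omega$. In particular, $\varphi=0$ in $\Omega\times J$. The construction of $\mathcal P$, applied to $\Box+a$, shows that $(\Box+a)y$ can be prescribed arbitrarily outside $\Omega\times J$ with $y\in\A_0$. Hence $\varphi=0$.

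So $\Box+a$ has a bounded right inverse $\Lambda_a$. The map $y\mapsto\overline y-\Lambda_a(a\overline y+g_0(y))$ is continuous on $L^2(Q_T)$ and has relatively compact range. Schauder's theorem gives a fixed point, which is a controlled solution.\qed

\subsubsection{The case of nonlinearities beyond the blow-up threshold}

We now drop \eqref{growth} and assume instead that, for some $p\in(1,1+1/d)$,
\begin{equation}\label{lip}
|g(s)-g(s')|\leq C(1+|s|+|s'|)^{p-1}|s-s'| .
\end{equation}

\begin{theorem}\label{beyond}
Let $d\geq2$ and assume {\rm(G)} and {\rm(F)}. Let $g$ satisfy \eqref{lip} and have neither an affine majorant nor an affine minorant. Then $(u_0,u_1)$ can be steered to $(z_0,z_1)$ in time $T$ by a control in $L^2(q_T)$ if and only if some $\overline y\in\A$ satisfies $\Box\overline y+g(\overline y)=0$ in $Q_T\setminus D$.
\end{theorem}

\pf The condition is necessary because $q_T\subset D$. Conversely, let $\overline y$ be as stated. For $\eps\in(0,1)$, let $\KK:=\{G:\|G\|_2\leq1\}\times\eps\mathcal C$, with the same topology as before. For $(G,\rho)\in\KK$, set $w:=\overline y+\rho-\mathcal PG$ and
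$$
\mathsf g(w):=1_{Q_T\setminus D}\big(g(w)-g(\overline y)\big),\qquad\widetilde G:=\frac{\mathsf g(w)}{\max(1,\|\mathsf g(w)\|_2)},\qquad F:=1_D\big(\mathcal R\widetilde G-\Box\overline y-g(w)\big).
$$
Proposition \ref{relax}, without the sign condition, gives $U\in\NN$, continuous in $(G,\rho)$, such that $e:=g(w+U)-g(w)-F$ satisfies $\|\Lambda e\|_Y\leq\eps$. The map $(G,\rho)\mapsto(\widetilde G,-\Lambda e)$ has a fixed point in $\KK$.

The function $w$ is bounded in $Z$ independently of $\eps$. At the fixed point, \eqref{lip}, H\"older's inequality and the energy estimate give
$$
\|G(t)\|_{L^2(\Omega)}\leq C\|(w-\overline y)(t)\|_{L^{2p}(\Omega)}\leq C\Big(\eps+\int_0^t\|G\|_{L^2(\Omega)}\Big),\qquad t<T/2,
$$
and the symmetric inequality holds for $t>T/2$. By Gronwall's lemma, $\|G\|_2\leq C\eps$. We choose $\eps$ so that $C\eps<1$, which forces $G=\mathsf g(w)$. Then $y:=w+U$ belongs to $\A$, and outside $q_T$
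$$
\Box y+g(y)=\Box\overline y-G-\mathcal RG+g(w)+F .
$$
In $D$, we have $G=0$ and this vanishes by the definition of $F$. Outside $D$, it equals $\Box\overline y+g(\overline y)=0$.\qed

\section{Additional comments}\label{sec3}

\textbf{1.} The integral condition in Theorem \ref{main} is sharp, by the argument of \cite{Z93}. Suppose that $\theta$ satisfies the other assumptions, that the integral in \eqref{theta} converges, and that $\overline\omega\neq\overline\Omega$. Take $g(s)=-s\,\theta(|s|)^2$. The solution of $y''=y\,\theta(y)^2$ with $y(0)=m$ and $y'(0)=m\,\theta(m)$ satisfies $y'\geq c\,y\,\theta(y)$, by conservation of energy. So it blows up at a time which tends to $0$ as $m\to\infty$. Choose data equal to these constants on a ball in $\Omega\setminus\overline\omega$. For $m$ large, finite speed of propagation shows that no control prevents the blow-up.

\medskip
\textbf{2.} When the control acts near the whole boundary, as in \cite{LZ}, no assumption on the domain is needed.

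\begin{theorem}\label{collar}
Let $\Omega$ be any bounded open subset of $\R^d$, $d\geq2$. Let $\omega\subset\Omega$ be open, with $\Omega\setminus\omega$ compact. Assume that $\Omega\setminus\omega$ contains no segment of length $T$. Then \eqref{NL} is exactly controllable in time $T$ for every continuous $g$ satisfying \eqref{growth}.
\end{theorem}

\pf Let $\widetilde\Omega$ be a ball containing $\overline\Omega$, and let $\widetilde\omega$ be the complement of $\Omega\setminus\omega$ in the closed ball. A ray which avoids $\widetilde\omega$ is a segment in $\Omega\setminus\omega$. So (G) holds and there is no focus. Extend the data by zero, and let $\widetilde y$ be given by Theorem \ref{main} in $\widetilde\Omega$. Take $\overline y\in\A$, and $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\Omega\setminus\omega$. Then $\chi\widetilde y+(1-\chi)\overline y$ belongs to $\A$ and solves the uncontrolled equation outside $q_T$.\qed

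\textbf{3.} Theorem \ref{beyond} applies to $\pm s\log^k(2+|s|)$ for all $k>0$, and to $\pm|s|^{p-1}s$ for $1<p<1+1/d$. The set $Q_T\setminus D$ has two parts, $\{t\leq\ell(x)\}$ and $\{t\geq T-\ell(x)\}$, separated by a slab. So the criterion splits into one condition on the initial state and one on the target. If $\Omega$ is convex, then $\ell=\operatorname{dist}(\cdot,\omega)$, and the first part is the region that no control can influence. In that case, the only obstruction to controllability is blow-up before the control arrives, forward from the initial state or backward from the target.

\medskip
\textbf{4.} Isolated foci, such as those of an ellipse, are allowed by (F). Here are three situations in which (F) holds.

\begin{prop}\label{propF}
Condition {\rm(F)} holds in each of the following cases.
\begin{itemize}
\item[(i)] The boundary is concave or flat, as seen from $\Omega$, at every point of $\partial\Omega\setminus\omega$.
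\item[(ii)] $\Omega$ is convex, its boundary is analytic with positive principal curvatures, and $\omega$ is arbitrary.
\item[(iii)] $\Omega$ belongs to a residual set of domains for the $C^\infty$ topology, and $\omega$ is arbitrary.
\end{itemize}
\end{prop}

\pf (i) Free flight and reflection on such a boundary preserve the strict divergence of a wave front \cite{Si}. So regular rays issued from a point do not refocus before meeting $\omega$, and almost no point is a focus.

(ii) All rays from interior points are regular, and $X^k_s$ is analytic on the connected set $\Omega\times\Sp$. Suppose that (F) fails. Then there are $k\geq1$ and a non-null set of points $x$ such that $X^k_\tau(x,\cdot)$ is constant for some $\tau>0$, first on an open set and then on the whole sphere. At such points, $\dot\sB_k\neq0$ for all $v$, $\sB_k(\tau_k)=0$ and $\partial_v\tau_k=0$. Since $\tau_k$ is a quotient of analytic functions, these two identities hold wherever it is defined.

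Near one of these points we thus have $\tau_k=\tau(x)$ and $X^k_{\tau(x)}(x,v)=\Phi(x)$ for all $v$. The invariance of $v\cdot dx$ gives $\Phi'(x)^\top\dot X^k=v+\nabla\tau(x)$. So $\Phi'(x)^\top$ has an inverse $L$, and $|L(v+\nabla\tau)|=1$ for all $v\in\Sp$. Comparing $v$ and $-v$ gives $\nabla\tau=0$. This is Maxwell's classical argument on perfect instruments.

By analyticity, there is a constant $\tau>0$ such that $X^k_\tau(x,v)$ is independent of $v$ for every $x\in\Omega$. Let $x$ tend to $x_0\in\partial\Omega$, with $v$ tangent at $x_0$. The first $k$ reflection points tend to $x_0$ and the deflections tend to $0$. Hence $X_\tau^k(x,\pm v)\to x_0\pm\tau v$, a contradiction.

(iii) Let $N:=2d+2$ and fix a countable dense set of directions. Let $x$ be a focus from which almost every ray is regular. There are $k\geq1$, $\tau$, $x'$ and an open set of regular directions on which $X_\tau^k(x,v)=x'$. In this open set, choose successively $v_1,\dots,v_N$ from the countable set, so that the first reflection point of the $i$-th ray is not among the first $k$ reflection points of any earlier ray. It suffices to show that, for fixed $k,v_1,\dots,v_N$, the domains admitting such a triple $(x,x',\tau)$ form a meagre set.

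Give the boundary an infinitesimal outward normal displacement $\psi$. The first variation of length shows that the component of $X_\tau^k(x,v_i)$ along the ray varies by
$$
-2\sum_{j=1}^k\psi(x_{ij})\cos\vartheta_{ij},
$$
where $x_{ij}$ are the reflection points and $\vartheta_{ij}$ the angles of incidence. The cosines are positive. By the choice of the $v_i$, these $N$ linear forms in $\psi$ are independent. Choose $N$ deformations on which they form an invertible matrix.

By the implicit function theorem, for any nearby domain the equations $X^k_\tau(x,v_i)=x'$ locally determine the $N$ amplitudes of these deformations as a smooth function of $(x,x',\tau)\in\R^{2d+1}$. Since $N>2d+1$, almost no amplitudes admit a solution. Hence the domains having a solution in a small compact neighborhood of $(x,x',\tau)$ form, locally, a closed set with empty interior. Countably many such neighborhoods suffice.\qed

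\textbf{5.} Two questions are left open. First, condition (F) is used only in Lemma \ref{rays}. We know no domain which violates it, but we do not prove that it always holds. It is of the same nature as the non-periodicity condition in Ivrii's conjecture on billiards. Second, the proof relies on a fixed point theorem and on very high frequencies. It gives neither a bound on the cost of control nor a convergent algorithm of the kind obtained in \cite{MT,CLM}.

\section{Appendix: results on the linear wave equation}

Let $S(t)$ be the wave group. It is unitary on each space $\boldsymbol X_\sigma:=\mathcal H^\sigma\times\mathcal H^{\sigma-1}$, and $\boldsymbol X_1=\boldsymbol V$. Under (G), the theorem of Bardos, Lebeau and Rauch \cite{BLR} states that every finite energy Dirichlet solution of $\Box u=0$ satisfies
\begin{equation}\label{obs}
\|(u,u_t)(0)\|_{\boldsymbol V}^2\leq C\int_{q_T}|u_t|^2 .
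\end{equation}
The next statement is a variant of the regularity results of Dehman and Lebeau \cite{DL} and of Ervedoza and Zuazua \cite{EZ}.

\begin{prop}\label{linear}
Under {\rm(G)}, there is a bounded linear operator $\Lambda:L^2(Q_T)\to\A_0$ satisfying \eqref{Lam}.
\end{prop}

\pf Let $\Pi(u_0,u_1):=(0,1_\omega u_1)$, and set
$$
\mathcal G_t:=\int_0^tS(-s)\Pi S(s)\,ds,\qquad\mathcal I_te:=\int_0^tS(-s)(0,e(s))\,ds .
$$
The operators $\mathcal G_t$ are self-adjoint on $\boldsymbol X_1$, and $\mathcal G_T$ is invertible by \eqref{obs}. Define $y=\Lambda e$ by
$$
(y,y_t)(t):=S(t)\big(\mathcal I_te-\mathcal G_t\mathcal G_T^{-1}\mathcal I_Te\big).
$$
Then $y\in\A_0$ and $\Box y=e$ outside $q_T$.

Conjugating $\mathcal G_t$ by $S(\sigma)$ shifts the interval of integration by $\sigma$. Hence $\|S(-\sigma)LS(\sigma)-L\|\leq C|\sigma|$ for $L=\mathcal G_t$, and then also for $L=\mathcal G_T^{-1}$. The space $\boldsymbol X_2$ consists of the $\Phi\in\boldsymbol X_1$ for which $\sup_{\sigma\neq0}\|S(\sigma)\Phi-\Phi\|/|\sigma|$ is finite, and this supremum is its norm. So these operators are uniformly bounded on $\boldsymbol X_2$. By self-adjointness they are uniformly bounded on $\boldsymbol X_0$, and by interpolation on $\boldsymbol X_{1/2}$.

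Finally, $L^q(\Omega)\subset\mathcal H^{-\sigma}$ with $\sigma=d(1/q-1/2)<1/2$. Thus $e\mapsto\mathcal I_{\cdot}e$ is bounded from $L^q(Q_T)$ to $C^{0,1-1/q}([0,T];\boldsymbol X_{1-\sigma})$. By Ascoli's theorem, this space embeds compactly in $C([0,T];\boldsymbol X_{1/2})$.\qed

We also use the following standard fact of geometric optics. It combines the WKB construction with propagation along transversally reflected rays; see \cite{Ra} and \cite[Section 24.2]{Ho}. Let $\beta\in C_c^\infty(\Omega)$ and $v\in\Sp$. Assume that the rays $X_s(x,v)$, $x\in\operatorname{supp}\beta$, are regular on $[a,b]$ and have no reflection for $|s|\leq s_0$. Then there are smooth Dirichlet solutions $u_\lambda(x,s)$ of the free wave equation such that, as $|\lambda|\to\infty$:
\begin{itemize}
\item $u_\lambda=\big(\beta(x-sv)+\lambda^{-1}\beta_\lambda(x,s)\big)e^{i\lambda(v\cdot x-s)}$ for $|s|\leq s_0$, with $\beta_\lambda$ bounded in $C^1$;
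\item $u_\lambda\to0$ in $C^1$ on every compact subset of $\overline\Omega\times[a,b]$ which does not meet these rays.
\end{itemize}

\begin{prop}\label{beam}
In the setting of Lemma \ref{rays}, let $I$ be a closed cube with $I\times\{t_0\}\subset O^*$. Let $v\in W$, $\alpha\in(0,1)$ and $\Gamma:=\{(X_s(x,v),t_0+s):x\in I,\ a\leq s\leq b\}$. There is a sequence $U_j\in\NN$ with the following properties.
\begin{itemize}
\item[(i)] $U_j$ tends weakly to $0$ in $L^2(Q_T)$, and $\sup_t\|U_j(t)\|^2_{L^2(\Omega)}\leq3|I|$.
\item[(ii)] If $\TT\subset(0,T)$ is measurable and $\OO$ is an open set containing the part of $\Gamma$ above $\TT$, then $U_j\to0$ in $L^2((\Omega\times\TT)\setminus\OO)$.
\item[(iii)] On $\{|t-t_0|\leq s_0\}$, $U_j-V_j\to0$ in $L^2$, where $V_j$ takes the values $1-\alpha$ and $-\alpha$ on $\Gamma$ and vanishes elsewhere.
\end{itemize}
\end{prop}

\pf Let $\varphi$ be the $1$-periodic function equal to $1_{[0,\alpha)}-\alpha$ on $[0,1)$. Its Fej\'er means $\varphi_N$ have mean zero and satisfy $|\varphi_N|\leq1$. Let $\beta$ be smooth and supported in $I$, with $0\leq\beta\leq1$, and put $s=t-t_0$. A finite sum of the solutions above gives a real free wave $u$ such that
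$$
u=\beta(x-sv)\,\varphi_N(\lambda(v\cdot x-s))+O(1/\lambda),\qquad u_t+v\cdot\nabla u=O(1/\lambda),\qquad|s|\leq s_0 .
$$
Its Cauchy data at time $t_0$ tend weakly to $0$ in $\boldsymbol X_0$, and their squared norm is at most $2|I|+o(1)$. Since $S(t)$ is unitary on $\boldsymbol X_0$, the same holds at all times.

By Lemma \ref{rays}(i), the compact set $(\overline\Omega\setminus\omega)\times\operatorname{supp}\chi'$ does not meet $\Gamma$. Therefore $e:=1_{Q_T\setminus q_T}\Box(\chi u)$ tends to $0$ in $L^2$ as $\lambda\to\infty$. The function $U:=\chi u-\Lambda e$ belongs to $\NN$, and $U-\chi u\to0$ in the energy norm.

Now let $\beta\to1_I$ in $L^2$ and $N\to\infty$, with $\lambda\to\infty$ fast enough. The resulting sequence satisfies (i), and it satisfies (iii) with $V_j=1_\Gamma\,\varphi(\lambda(v\cdot x-s))$. It also tends to $0$ in $L^2$ on every compact subset of $\overline{Q_T}\setminus\Gamma$. This gives (ii) when $\TT$ is compact. The general case follows from the uniform bound in (i), by approximating $\TT$ from inside by compact sets.\qed

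\end{document}
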